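\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\psl}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\FF}{\mathbb F}
\newcommand{\Ad}{\mathbb A}
\newcommand{\pP}{\mathfrak p}
\newcommand{\OO}{\mathcal O}
\newcommand{\cc}{\mathcal C}
\begin{document}
\title{Fake quadrics from irreducible lattices over totally real fields of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
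\maketitle

\begin{abstract}
We determine which commensurability classes of irreducible lattices in $\psl_2(\RR)\times\psl_2(\RR)$ contain the fundamental group of a fake quadric. Up to conjugation and the interchange of the factors there are exactly $138$ such classes. They are defined over $28$ totally real fields, whose degrees are $2,3,4$ and $5$. We construct a fake quadric in each class.
\end{abstract}

\section{Introduction}
By a \textbf{fake quadric} we mean a minimal complex surface of general type with
$$q=p_g=0,\quad c_1^2=8,\quad c_2=4,$$
so that its Betti numbers are those of $\PP^1\times\PP^1$. Szab\'o \cite{Sz} has recently shown that such a surface need not be covered by the product $\HH\times\HH$ of two upper half planes. Those which are covered by $\HH\times\HH$ are of two kinds. Quotients by reducible lattices were classified by Bauer, Catanese and Grunewald \cite{BCG}. An irreducible lattice in $\psl_2(\RR)\times\psl_2(\RR)$ is arithmetic, and its commensurability class $\cc(k,B)$ is given by a quaternion algebra $B$ over a totally real field $k$. The first fake quadrics of this second kind were found by Kuga, Shavel \cite{Sh}, Otsubo \cite{Ot} and Takeuchi \cite{Ta}.

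Their classification was begun by D\v zambi\'c \cite{Dz}. He proved that $[k:\QQ]\le 33$, and for quadratic $k$ he gave a list of classes, two of which he could not show to be non-empty. Linowitz, Stover and Voight \cite{LSV} reduced the problem in all degrees to an explicit finite list of maximal lattices, allowing also lattices which interchange the factors. They observed that their list disagrees with that of \cite{Dz}. Their conditions on volume and torsion are necessary ones, and they do not decide which of the listed lattices have a torsion-free subgroup of the required index. For quadratic $k$, D\v zambi\'c and Ebrahimi \cite{DE} have solved the related problem of finding the unit groups of maximal orders whose quotient has $p_g=0$.\\

In this paper we decide for every class $\cc(k,B)$ of lattices in $\psl_2(\RR)\times\psl_2(\RR)$ whether it contains a lattice of a fake quadric (Theorem \ref{main}). The answer depends only on $k$ and on the set $R$ of finite places at which $B$ ramifies. It is positive for exactly $59$ pairs $(k,R)$, listed in Tables \ref{quad} and \ref{high}. These give $138$ commensurability classes, of which $28$, $49$, $41$ and $20$ are defined over fields of degree $2$, $3$, $4$ and $5$. In particular the optimal bound for the degree is $5$. The two undecided classes of \cite{Dz} are non-empty, and six algebras over quadratic fields have to be added to the list given there.

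The answer also has a conceptual form. Let $A$ be the totally definite quaternion algebra over $k$ with finite ramification $R$. Apart from six explicit pairs $(k,R)$, the class $\cc(k,B)$ contains a lattice of a fake quadric if and only if all maximal orders of $A$ are conjugate. The proof has four steps.
\begin{itemize}
\item By the Jacquet--Langlands correspondence, a fake quadric forces every spinor genus of maximal orders of $A$ to consist of one conjugacy class.
\item The number of spinor genera is the invariant $[k_B:k]$, which is the main obstacle to good volume estimates. We show that it equals $1$, with a single exception.
\item We construct the lattices. A theorem of Kirschmer and Lorch \cite{KL} then shows that no further field can occur.
\item Five remaining pairs are excluded by a local argument. For this we have to show that the lattices in question are congruence subgroups.
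\end{itemize}
The list of \cite{LSV} is not used. The machine computations we rely on are the theorem of \cite{KL} and standard data on number fields of small discriminant. As in \cite{Dz}, all lattices preserve the two factors.

\section{Preliminaries}
Throughout, $k$ is a totally real field of degree $n\geq2$ and discriminant $d_k$, and $B$ is a division quaternion algebra over $k$ which is unramified at exactly two infinite places. The set $R$ of its finite ramified places has $r\equiv n\bmod 2$ elements. We write $\pP_q$ for a prime of \emph{norm} $q$. For the arithmetic of quaternion algebras we refer to \cite{VoB}.

\subsection{Arithmetic lattices and volumes}
For $\Gamma\in\cc(k,B)$ put $X_\Gamma=\Gamma\backslash\HH\times\HH$ and $\chi(\Gamma)=vol(X_\Gamma)/16\pi^2$. By \cite{MS} we have $b_1(X_\Gamma)=0$, and $X_\Gamma$ is a fake quadric if and only if $\Gamma$ is torsion-free and $\chi(\Gamma)=1$.

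Let $E$ be the maximal elementary abelian $2$-extension of $k$ which is unramified at all finite places. Put $g=[E:k]$, and let $[v]\in\Gal(E/k)$ be the Frobenius element of $v$. For a finite set $\Sigma$ of finite places, let $t(\Sigma)$ be the degree of the largest subextension of $E/k$ in which all $v\in\Sigma$ split. For $\Sigma=R$ this subextension is called $k_B$. Let $H(\Sigma)\subset k^*/k^{*2}$ be the group of totally positive classes with even valuation outside $\Sigma$. By class field theory
$$|H(\Sigma)|=2^{|\Sigma|}\,t(\Sigma),$$
and $H(\Sigma)$ has an element of odd valuation at all places of $\Sigma$ if and only if $\prod_{v\in\Sigma}[v]=1$. Put
\begin{equation}\label{mdef}
m=2^{1-n}|\zeta_k(-1)|=\frac{2d_k^{3/2}\zeta_k(2)}{(2\pi)^{2n}},\qquad e_v=\frac{Nv-1}{2},\qquad M(\Sigma)=m\prod_{v\in\Sigma}e_v .
\end{equation}
We write $t,H,M$ for $t(R),H(R),M(R)$.

The following facts are due to Borel \cite{Bo}; see also \cite[Section 2.2]{Dz}. Every lattice in $\cc(k,B)$ lies in a group $\Gamma^+_{S,\OO}$. Here $\OO$ is a maximal order, $S$ is a finite set of primes disjoint from $R$, and $\Gamma^+_{S,\OO}$ consists of the elements of totally positive reduced norm which normalize an Eichler order of level $\prod_{v\in S}v$ in $\OO$, taken modulo $k^*$. For $S=\emptyset$ we write $N\Gamma^+_\OO$. The reduced norm maps $\Gamma^+_{S,\OO}$ onto $H(R\cup S)$. Its kernel $\Gamma^1_S$ is the norm-1 group of the Eichler order modulo $\pm1$, and
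\begin{equation}\label{vol}
\chi(\Gamma^1_S)=m\prod_{v\in R}(Nv-1)\prod_{v\in S}(Nv+1),\qquad \chi(N\Gamma_\OO^+)=M/t .
\end{equation}
We use the notation $N\Gamma_\OO^+$ for other quaternion algebras over $k$ as well. If such an algebra has finite ramification $\Sigma$ and is unramified at exactly one infinite place, then $N\Gamma_\OO^+$ is a cocompact Fuchsian group, and its signature $(h;\nu_1,\dots,\nu_s)$ satisfies
\begin{equation}\label{area}
2h-2+\sum_{i}(1-1/\nu_i)=2M(\Sigma)/t(\Sigma).
\end{equation}

\subsection{Elements of finite order}
Define
$$T(\Sigma)=\{a\in H(\Sigma)\mid -a\notin k_v^{*2}\text{ for all }v\in\Sigma\},\qquad T=T(R).$$
We call an odd prime $\ell$ a \textbf{torsion prime} of $\Sigma$ if $k(\zeta_\ell)/k$ is quadratic and no $v\in\Sigma$ splits in it. The maximal orders of a totally definite algebra with finite ramification $\Sigma$ fall into $t(\Sigma)$ spinor genera, which are distinguished by the reduced norms of conjugating ideles. The next lemma is a variant of the criteria of \cite{CF00}.

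\begin{lemma}\label{torsion}
Let $D$ be a quaternion algebra over $k$ with finite ramification $\Sigma$, and let $\OO$ denote a maximal order of $D$. The reduced norm of an involution of $N\Gamma_\OO^+$ lies in $T(\Sigma)$. Conversely, let $a\in T(\Sigma)$ and $L=k(\sqrt{-a})$. Then $N\Gamma_\OO^+$ contains an involution of norm $a$
\begin{enumerate}
\item[a)] for every $\OO$, if $D$ is not totally definite;
\item[b)] for some $\OO$ in each of at least half of the spinor genera, if $D$ is totally definite. All spinor genera are obtained unless $\Sigma=\emptyset$ and $L\subset E$.
\end{enumerate}
Statements a) and b) also hold for elements whose order is a torsion prime $\ell$, with $L=k(\zeta_\ell)$.
\end{lemma}
\begin{proof}
An involution is represented by a non-central $x$ with $x^2=-\Nrd(x)$, which gives the first claim. Conversely, $L$ embeds into $D$. At each $v\notin\Sigma$ the element $\sqrt{-a}$, resp.\ $\zeta_\ell$, is a scalar multiple of an integral unit. So it normalizes some maximal order, and then also all conjugates of this order by ideles of $L$. By class field theory these conjugates meet all spinor genera, unless $L$ lies in the corresponding class field, in which case they meet half of them. The latter requires $\Sigma=\emptyset$, because no $v\in\Sigma$ splits in $L$. In case a), strong approximation describes the conjugacy classes of maximal orders by a class field which is real at the unramified infinite places of $D$. It cannot contain $L$.
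\end{proof}

\begin{lemma}\label{Tbig}
If $T(\Sigma)\neq\emptyset$, then $|T(\Sigma)|\geq t(\Sigma)$.
\end{lemma}
\begin{proof}
For $v\in\Sigma$ the set $Z_v=\{b\in H(\Sigma)\mid -b\in k_v^{*2}\}$ is empty or an affine subspace of the $\FF_2$-vector space $H(\Sigma)$. A point $a\in T(\Sigma)$ therefore lies in an affine subspace of codimension at most one which is disjoint from $Z_v$. The intersection of these subspaces lies in $T(\Sigma)$ and has at least $2^{-|\Sigma|}|H(\Sigma)|$ elements.
\end{proof}

Elements of order $4$ and $6$ are represented by $1+\zeta_4$ and $1+\zeta_6$. Hence they can occur in $N\Gamma_\OO^+$ only if $2\in H(\Sigma)$, resp.\ $3\in H(\Sigma)$.

\subsection{Fake quadrics and definite quaternion algebras}
Let $A$ be the totally definite quaternion algebra over $k$ with finite ramification $R$. We call $(k,R)$ \textbf{admissible} if each of the $t$ spinor genera of maximal orders of $A$ is a single conjugacy class.

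\begin{thm}\label{JL}
If $\cc(k,B)$ contains a lattice of a fake quadric, then $(k,R)$ is admissible.
\end{thm}
\begin{proof}
Let $G$ and $G_A$ be the adjoint groups of $B$ and $A$, and identify their finite adelic points. Let $\mathcal K_S\subset G(\Ad_f)$ be the normalizer of the Eichler order which defines $\Gamma^+_{S,\OO}$, and let $\Gamma\subset\Gamma^+_{S,\OO}$ be a lattice of a fake quadric.

Suppose that $(k,R)$ is not admissible. Then some function on $G_A(k)\backslash G_A(\Ad_f)/\mathcal K_\emptyset$ does not factor through the reduced norm. So $G_A$ has an infinite-dimensional automorphic representation which is trivial at infinity and has a $\mathcal K_\emptyset$-fixed vector. By \cite{JL} it corresponds to an automorphic representation $\pi$ of $G$ with the same finite part. The component of $\pi$ is the discrete series of weight $2$ at the two unramified infinite places, and trivial at the other infinite places.

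Let $v\in S$, let $\varphi\in\pi_v$ be the spherical vector, and let $w$ be the Atkin--Lehner element. Then $\varphi+w\varphi$ is fixed by the normalizer of the Eichler order. It is non-zero, since otherwise $\CC\varphi$ would be stable under $\PGL_2(k_v)$. Hence $V=\pi^{\mathcal K_S}\neq0$.

By strong approximation, the orbits of $G(k\otimes\RR)$ on $G(k)\backslash G(\Ad)/\mathcal K_S$ are the fibres of the reduced norm map to a finite group. The characters $\eta$ of this group are quadratic idele class characters which are trivial at the two unramified infinite places. Up to a constant, the restriction of $0\neq f\in V$ to the orbit of $1$ is $\sum_\eta(\eta\circ\Nrd)f$. The representations $\pi\otimes\eta$ are pairwise non-isomorphic. Indeed, if $\pi\otimes\eta\cong\pi$ and $\eta\ne1$, then the transfer of $\pi$ to $\GL_2$ is induced from the quadratic extension defined by $\eta$ \cite{LL}. As it is a discrete series at all infinite places, this extension is totally imaginary, which is not the case.

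So $f$ does not vanish on the orbit of $1$. After translating $f$ by an element of $\PGL_2(\RR)^2$, it does not vanish on $\Gamma\backslash\psl_2(\RR)^2$. Thus a product of two discrete series of weight $\pm2$ occurs in $L^2(\Gamma\backslash\psl_2(\RR)^2)$. Matsushima's formula gives $b_2(X_\Gamma)>2$, a contradiction.
\end{proof}

\begin{cor}\label{finite}
Let $(k,R)$ be admissible, and let $F_1,\dots,F_t$ be the normalizers modulo $k^*$ of representatives of the maximal orders of $A$.
\begin{enumerate}
\item[a)] Each $F_i$ is a subgroup of $SO(3)$ of order $I:=t/M$. Every torsion prime of $R$ divides $I$.
\item[b)] If $R\neq\emptyset$ or $t=1$, then $T$ is the set of norms of the involutions of $F_1$. In particular $|T|\le3$, the integer $I$ is odd if and only if $T=\emptyset$, and $|T|\geq2$ implies $4\mid I$.
\end{enumerate}
\end{cor}
\begin{proof}
By Eichler's mass formula, the sum of $1/|N\Gamma_\OO^+|$ over the conjugacy classes of maximal orders $\OO$ of $A$ is $M$. The spinor genera correspond to translates of one subset of $G_A(k)\backslash G_A(\Ad)$, so each contributes $M/t$. A finite subgroup of $SO(3)$ has at most three conjugacy classes of involutions, and only one if its order is $2$ modulo $4$. Now apply Lemma \ref{torsion}.
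\end{proof}

\subsection{Lower volume bounds}
Following Chinburg and Friedman \cite{CF86}, we apply discriminant bounds to an unramified extension of $k$. For $y>0$ let $f(x)=9(\sin u-u\cos u)^2/u^6$ with $u=x\sqrt y$, and put
$$J_1=\int_0^\infty\frac{1-f(x)}{\sinh x}\,dx,\qquad J_2=\int_0^\infty\frac{f(x)}{2\cosh^2(x/2)}\,dx .$$
Let $\gamma$ be Euler's constant. The unconditional inequality of Odlyzko and Poitou \cite{Po} for a number field $K$ with $r_1$ real places reads
$$\log|d_K|\geq[K:\QQ](\gamma+\log4\pi-J_1)+r_1J_2-\frac{12\pi}{5\sqrt y}+4\sum_{\mathfrak P}\sum_{j\geq1}\frac{\log N\mathfrak P}{1+N\mathfrak P^j}f(j\log N\mathfrak P).$$
For $y=1$ one has $J_1<0.4775$ and $J_2>0.671$. For $y=1/2$ one has $J_1<0.297$ and $J_2>0.784$.

Take $K=E$, so that $|d_K|=d_k^g$, and let $\rho$ be the number of real places of $k$ which stay real in $E$. Combining the inequality with (\ref{mdef}) we get
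\begin{align}
\log m&>0.693+0.27\,n+\rho-11.31/g+\textstyle\sum_v\mu_v&&(y=1),\label{one}\\
\log m&>0.693+0.54\,n+1.17\,\rho-16/g+\textstyle\sum_v\mu_v&&(y=1/2).\label{half}
\end{align}
Here, for a prime $v$ of norm $q$,
$$\mu_v=\log\frac{q^2}{q^2-1}+6\log q\sum_j\frac{f(j\log q)}{1+q^j}>0,$$
where $j$ runs over all positive integers if $[v]=1$ and over the even ones otherwise. Taking $K=k$ gives the same inequalities with $1$ in place of $g$ and $n$ in place of $\rho$.

To bound $\log M$ instead of $\log m$, one replaces $\mu_v$ by $\lambda_v=\mu_v+\log e_v$ for $v\in R$. We have $\lambda_v\geq\log(q^2/(2q+2))$, which exceeds $2$ for $q\geq16$. For smaller $q$, the first terms of the series give the following bounds.
\begin{itemize}
\item For both values of $y$: if $[v]=1$, then $\lambda_v>1.64$, and even $\lambda_v>2$ when $q\geq13$.
\item For $y=1$: $\mu_v>0.34$ if $q\le3$.
\item For $y=1/2$: $\lambda_v>0.39$ and $\mu_v>1.08$ if $q=2$, and $\lambda_v>0.52$ if $q\geq3$.
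\end{itemize}

\begin{lemma}\label{rho}
We have $\rho\geq1$ if $n=3$, or if $n$ is odd and $g\le4$. If $n\geq3$ and $R\neq\emptyset$, then
\begin{equation}\label{star}
\log M>3.6-16/g .
\end{equation}
\end{lemma}
\begin{proof}
If $\sqrt a,\sqrt b\in E$, the Hilbert symbol $(a,b)_v$ is trivial at all finite places. So the number of real places at which $a$ and $b$ are both negative is even, also for $a=b$. This gives the first claim. The second follows from (\ref{half}), using $\rho\geq1$ for $n=3$ and $r\geq2$ for $n=4$.
\end{proof}

\section{Fake quadrics associated with a totally real field}
Table \ref{fields} lists the fields which will occur, with their standard invariants. Each polynomial has discriminant $d_k$, and we denote a root by $\theta$. The primes of small norm can thus be read off from the polynomial. For the completeness of the short lists of fields used below we refer to \cite{VoF}.

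\begin{table}[ht]
\centering\small
\begin{tabular}{|c|cccccccccc|}
\hline
$d_k$&5&8&12&13&17&21&24&28&33&60\\
$1/m$&60&24&12&12&6&6&4&3&2&1\\
$g$&1&1&2&1&1&2&2&2&2&4\\
\hline
\end{tabular}

\medskip
\begin{tabular}{|r|l|c|c||r|l|c|c|}
\hline
$d_k$&$k$&$1/m$&$g$&$d_k$&$k$&$1/m$&$g$\\
\hline
49&$\QQ(\cos 2\pi/7)$&84&1&1957&$x^4-4x^2-x+1$&12&1\\
81&$\QQ(\cos 2\pi/9)$&36&1&2000&$\QQ(\cos\pi/10)$&12&2\\
148&$x^3-x^2-3x+1$&12&1&2304&$\QQ(\sqrt2,\sqrt3)$&8&2\\
169&$x^3-x^2-4x-1$&12&1&2777&$x^4-x^3-4x^2+x+2$&6&1\\
229&$x^3-4x-1$&6&2&4352&$x^4-6x^2-4x+2$&3&2\\
257&$x^3-x^2-4x+3$&6&2&4752&$x^4-2x^3-3x^2+4x+1$&3&2\\
316&$x^3-x^2-4x+2$&3&1&24217&$x^5-5x^3-x^2+3x+1$&12&1\\
321&$x^3-x^2-4x+1$&4&1&36497&$x^5-2x^4-3x^3+5x^2+x-1$&6&2\\
725&$x^4-x^3-3x^2+x+1$&60&1&38569&$x^5-5x^3+4x-1$&6&2\\
1125&$\QQ(\cos2\pi/15)$&30&2&&&&\\
\hline
\end{tabular}
\caption{Ten quadratic and nineteen further fields}\label{fields}
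\end{table}

\subsection{The invariant $[k_B:k]$}
We begin with a remark on quadratic fields. If $n=2$, at most two primes have norm $2$, so (\ref{mdef}) gives $d_k^{3/2}\le18\pi^4M$. By genus theory $g=2^{\omega-1}$, where $\omega$ is the number of prime divisors of $d_k$. If $(k,R)$ is admissible, then $M=t/I$, so the numerator of $m$ is a power of $2$. By \cite[Lemma 3.2]{Dz}, or by Siegel's formula for $\zeta_k(-1)$, the discriminants $d_k\le230$ with this property and with $g\geq2$ are
\begin{equation}\label{qlist}
12,\ 21,\ 24,\ 28,\ 33,\ 60,\ 65,\ 69,\ 77,\ 145,\ 161,\ 221 .
\end{equation}
Here $g=4$ for $d_k=60$, and $g=2$ otherwise.

\begin{lemma}\label{caseA}
If $(k,R)$ is admissible, $R\neq\emptyset$ and $T\neq\emptyset$, then $t=1$.
\end{lemma}
\begin{proof}
Let $t\geq2$. Lemma \ref{Tbig} and Corollary \ref{finite} give $t=2$ and $4\mid I$. So $M=2/I\le1/2$, that is, $\log M<-0.693$.

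Let $n=2$. Then $d_k\le91$. For $d_k=60$ we need $R=\{\pP_2,\pP_3\}$, which has $t=1$. For the other fields in (\ref{qlist}) all primes of $R$ split in $E$. For $d_k=12,21,24,28,33$ the two smallest such primes have norms $(13,13)$, $(4,7)$, $(3,19)$, $(2,25)$, $(3,25)$, so $M\geq3/4$. For $d_k=65,69,77$ we have $m\geq1$, and no such prime has norm $2$. So $M\geq1$.

Let $n\geq3$. By (\ref{star}) we have $g=2$. So all primes of $R$ split in $E$, and (\ref{one}) gives
$$\log M>-4.962+0.27\,n+\rho+1.64\,r .$$
By Lemma \ref{rho} this leaves only $R=\{v\}$, with $n=3$ and $I\in\{4,8\}$, or with $n=5$ and $I=4$. As $3\nmid I$, we have $\sqrt{-3}\in k_v$.

If $I=8$, then $F_1$ has an element of order $4$, so $2\in H$. All dyadic primes other than $v$ then have even ramification index. Since $n$ is odd, $v$ is dyadic of odd local degree. This contradicts $\sqrt{-3}\in k_v$.

Let $I=4$. Write $H=\{1,\epsilon,a,\epsilon a\}$, where $a$ and $\epsilon a$ have odd valuation at $v$. These two classes lie in $T$. Hence $F_1$ is a Klein four group and $T=\{\epsilon,a,\epsilon a\}$. So $1\notin T$, and $k_v$ contains $\zeta_{12}$. Thus either $Nv\geq13$, or $v$ divides $6$ and has local degree $4$.

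For $n=5$ the displayed bound is $-0.972$. In the first case it improves by $0.36$. In the second case there is another prime of norm $2$ or $3$, which improves it by $0.34$. Both are contradictions. For $n=3$ we get $Nv\geq13$, so $m\le1/12$ and $d_k\le187$. The four cubic fields in this range have $g=1$.
\end{proof}

The comparison with a Fuchsian group in the next proof is a form of the ``Fuchsian gambit'' of \cite{LSV}.

\begin{lemma}\label{caseB}
If $(k,R)$ is admissible and $T=\emptyset$, then $t=1$.
\end{lemma}
\begin{proof}
No element of $H$ has odd valuation at all places of $R$. So $\prod_{v\in R}[v]\neq1$ and $g\geq2t$. Also $M\le t$. Assume $t\geq2$.

We first show $t\le16$. Choose $v\in R$ with $[v]\neq1$, and put $R'=R\setminus\{v\}$ and $t'=t(R')\geq t$. If $r\le2$, then $t'=2t$. Consider the Fuchsian group with finite ramification $R'$. By (\ref{area}),
\begin{equation}\label{gambit}
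2h-2+\sum_i(1-1/\nu_i)=\frac{2M}{e_vt'}\le\frac{4t}{t'} .
\end{equation}
If $T(R')\neq\emptyset$, Lemmas \ref{torsion} and \ref{Tbig} give $t\le|T(R')|\le s\le12$. Otherwise $r\geq2$ and all $\nu_i$ are odd. The quotient $H(R')$ of the Fuchsian group is then generated by $2h$ elements, so $r-1+\log_2t'\le2+4t/t'$. This gives $t\le16$ as well.

Next we show that $t=2$ and $g=4$. For $n\geq3$ this follows from $\log t>3.6-16/g$ and $g\geq2t$. For $n=2$ we have $d_k^{3/2}\le9\pi^4g$, which forces $g=4$ and $d_k\le230$, hence $d_k=60$.

The elements $[v]$ with $v\in R$ now generate a group of order $2$, and an odd number of them is non-trivial. So if $n$ is even, some prime of $R$ splits in $E$. For $d_k=60$ such a prime has norm at least $11$, which gives $M>2$. For $n\geq3$, inequality (\ref{half}) reads
$$0.694>\log M>-3.307+0.54\,n+1.17\,\rho+\sum_{v\in R}\lambda_v+\sum_{v\notin R}\mu_v .$$
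The right side exceeds $0.88$ for even $n\geq4$ and $0.95$ for odd $n\geq5$. So $n=3$, and the two sums together are less than $1.22$.

Since $1\notin T$, some $v\in R$ has $\sqrt{-1}\in k_v$. Either $Nv\geq5$ or $k_v=\QQ_2(\sqrt{-1})$. If $r\geq3$, it follows that not all primes of $R$ have norm $2$, and the sums exceed $2\cdot0.39+0.52$. If $r=1$ and $v$ is dyadic, there is a second prime of norm $2$, and the sums exceed $0.39+1.08$.

Finally let $r=1$ and $Nv\geq5$. Then the left side of (\ref{gambit}) is at most $1/2$. As $|T(\emptyset)|=4$, at least four of the $\nu_i$ are even. One of the $\nu_i$ is divisible by $3$. It is odd, because $3\notin H(\emptyset)$ in odd degree. So the left side is at least $2/3$, a contradiction.
\end{proof}

\begin{lemma}\label{caseC}
If $(k,\emptyset)$ is admissible and $t\geq2$, then $k=\QQ(\cos2\pi/15)$.
\end{lemma}
\begin{proof}
Here $n\geq4$ is even, $g=t$, and $T=H$ has $t$ elements. Each of them is the norm of an involution in at least half of the $F_i$. So $t/2\le3$, that is, $t\le4$. The field $E$ has only $t-1$ quadratic subextensions, so some element of $T$ occurs in all $F_i$. Hence some $F_i$ has two classes of involutions. As $3$ is a torsion prime, we get $12\mid I$ and $m\le t/12$.

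For $t=4$, (\ref{one}) gives $\log m>-1.06>\log(1/3)$. So $t=2$ and $m=2/I\le1/6$. Now use (\ref{one}) with $K=k$. It excludes $n\geq8$, and for $n=6$ it gives $I\le40$.

For $n=6$ we also have $d_k<464000$ by (\ref{mdef}), so $d_k$ is $300125$, $371293$, $434581$ or $453789$. Each of these fields contains $\cos2\pi/7$ or $\cos2\pi/13$. So $7$ or $13$ is a torsion prime and $I\geq84$, which is impossible.

For $n=4$ we have $d_k<3450$. The fields in this range which are not in Table \ref{fields} have $d_k=1600$, $2048$, $2225$, $2525$, $2624$ and $m=\frac7{120},\frac5{48},\frac1{10},\frac7{120},\frac18$. The conditions $12\mid 2/m$ and $g=2$ leave $d_k=1125$ and $d_k=2000$. In the second case $I=24$, although $5$ is a torsion prime.
\end{proof}

The type number of $A$ is the number of conjugacy classes of its maximal orders. The three lemmas and Theorem \ref{JL} prove

\begin{thm}\label{typeone}
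Assume that $\cc(k,B)$ contains a lattice of a fake quadric, and that $(k,R)$ is not $(\QQ(\cos2\pi/15),\emptyset)$. Then $k_B=k$, and $A$ has type number one.
\end{thm}

\subsection{Lattices of fake quadrics}
For $a\in H(R\cup S)$ let $\Delta_a\subset\Gamma^+_{S,\OO}$ be the group of elements of norm $1$ or $a$. Such groups appear in \cite{Sh}. We combine them with congruence conditions, as in \cite{Ot} and \cite{Dz}.

For $v\in R$ put $w_v=Nv+1$, and for $v\in S$ put $w_v=Nv-1$. In both cases the local normalizer modulo $k_v^*$ is an extension of the dihedral group of order $2w_v$ by a pro-$p$ group, where $v\mid p$. The projection $\phi_v$ is given on units by reduction modulo the radical of the order. Elements whose norm has odd valuation map to reflections. Elements whose norm is a square map to squares of rotations, which form a cyclic group of order $c_v=w_v/\gcd(2,w_v)$. By strong approximation, $\Gamma^1_S$ maps onto this cyclic group.

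If $\Gamma^1_S$ has an element of prime order $\ell$, it follows that
\begin{equation}\label{ell}
\begin{gathered}
k(\zeta_{2\ell})/k\text{ is quadratic, no $v\in R$ splits in it,}\\
\text{and $\ell\mid c_v$ for all $v\in R\cup S$ which do not divide $\ell$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{construct}
Assume that $a=1$, or that $-a$ is a square at some place of $R$, or that $-a$ is a non-square unit at some odd place of $S$. Then all elements of prime order of $\Delta_a$ lie in $\Gamma^1_S$.

Let moreover $v\in R\cup S$, and let $u$ be a divisor of $c_v$ which is prime to $c_v/u$. If $u$ is even, assume that $a$ is a square or has odd valuation at $v$. Then $\Delta_a$ has a subgroup of index $u$ without elements of prime order dividing $u$.
\end{lemma}
\begin{proof}
For $a\neq1$ the hypothesis excludes involutions of norm $a$ locally. This proves the first claim. Divide $\phi_v(\Delta_a)$ by its group of rotations of order $c_v/u$. The image of $\Gamma^1_S$ in the quotient is cyclic of order $u$ and has index at most $2$. By our assumptions it has a complement, and we take the preimage of this complement. An element of $\Gamma^1_S$ of prime order dividing $u$ has non-trivial image in the cyclic group, so it does not lie in the preimage.
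\end{proof}

In Tables \ref{quad} and \ref{high} the sets $R$ and $S$ are given by the norms of their elements, and $I=1/\chi(N\Gamma_\OO^+)$. An entry $u_q$ means that Lemma \ref{construct} is applied with this $u$ at $v=\pP_q$. The symbol $\pi_q$ denotes a totally positive generator of $\pP_q$. The norms determine $R$ up to automorphisms of $k$, except in three cases, where we make the following choices:
\begin{itemize}
\item For $d_k=316$ and $d_k=321$, the prime in $R$ is the one which is ramified over $\QQ$.
\item For $d_k=17$ and $R=\{\pP_2,\pP_{13}\}$, the element $a=\frac{5+\sqrt{17}}2$ generates $\pP_2$ and is congruent to $10$ modulo $\pP_{13}$.
\end{itemize}
Among conjugate sets we take $\pP_3=(a)$ for $d_k=13$. For $d_k=33$ we take $\pP_2$ such that $\sqrt{33}\equiv1\bmod 8$ in $k_{\pP_2}$.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{|r|c|c|c|c||r|c|c|c|c|}
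\hline
$d_k$&$R$&$I$&$a$&$u$&$d_k$&$R$&$I$&$a$&$u$\\
\hline
5&4, 5&20&1&$5_4$&12&3, 13&2&2&1\\
5&4, 9&10&2&$5_4$&13&3, 3&12&$*$&$*$\\
5&4, 11&8&1&$2_{11}$&13&3, 4&8&1&$2_3$\\
5&4, 41&2&2&1&13&3, 13&2&$(5+\sqrt{13})/2$&1\\
5&5, 11&6&$(5+\sqrt5)/2$&$3_5$&17&2, 2&24&$*$&$*$\\
5&5, 31&2&$(5+\sqrt5)/2$&1&17&2, 13&2&$(5+\sqrt{17})/2$&1\\
8&2, 7&16&1&$4_7$&21&3, 4&4&3&$2_3$\\
8&2, 9&12&1&$3_2$&21&4, 5&2&3&1\\
8&2, 17&6&$2+\sqrt2$&$3_2$&24&2, 3&8&1&$2_3$\\
8&2, 25&4&1&1&24&3, 5&2&2&1\\
8&7, 9&2&3&1&28&2, 3&6&2&$3_2$\\
12&2, 3&24&1&$3_2\cdot2_3$&28&2, 7&2&$3+\sqrt7$&1\\
12&2, 13&4&1&1&33&2, 3&4&$6+\sqrt{33}$&$2_3$\\
12&2, 25&2&2&1&60&2, 3&2&2&1\\
\hline
\end{tabular}
\caption{The $28$ pairs $(k,R)$ with $n=2$}\label{quad}
\end{table}

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.1}
\begin{tabular}{|r|c|c|c|c|c||r|c|c|c|c|c|}
\hline
$d_k$&$R$&$I$&$S$&$a$&$u$&$d_k$&$R$&$I$&$S$&$a$&$u$\\
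\hline
49&7&28&13&$\pi_{13}$&$2_{13}$&257&5&3&--&$\theta+2$&$3_5$\\
49&8&24&7&2&$3_7$&316&2&6&--&1&$3_2$\\
49&13&14&--&1&$7_{13}$&321&3&4&--&1&$2_3$\\
49&29&6&--&1&$3_{29}$&725&$\emptyset$&60&11&1&$5_{11}$\\
49&43&4&--&1&$2_{43}$&1125&$\emptyset$&60&59&3&1\\
81&3&36&17&3&$2_3$&1125&5, 16&2&--&3&1\\
81&19&4&--&1&$2_{19}$&1957&$\emptyset$&12&--&$*$&$*$\\
81&37&2&--&1&1&1957&3, 7&4&--&$\theta+2$&$2_3$\\
148&2&24&5&1&$2_5$&2000&4, 5&4&--&1&1\\
148&5&6&--&1&$3_5$&2304&2, 9&4&--&1&1\\
148&13&2&--&1&1&2777&$\emptyset$&6&--&$*$&$*$\\
169&5&6&--&1&$3_5$&4352&2, 7&2&--&$\theta(\theta+1)(\theta+2)$&1\\
169&13&2&--&1&1&4752&3, 4&2&--&2&1\\
229&2&12&--&$*$&$*$&24217&5&6&--&1&$3_5$\\
229&4&4&--&$*$&$*$&38569&13&1&--&$\theta+2$&1\\
229&7&2&--&$*$&$*$&&&&&&\\
\hline
\end{tabular}
\caption{The $31$ pairs $(k,R)$ with $n\geq3$}\label{high}
\end{table}

\begin{thm}\label{exist}
If $(k,R)$ appears in Table \ref{quad} or Table \ref{high}, then $\cc(k,B)$ contains a lattice of a fake quadric, for every choice of the two unramified infinite places.
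\end{thm}
\begin{proof}
Consider first the rows without asterisks. The hypotheses of Lemma \ref{construct} are read off from the tables. For the entries involving $\theta$, note that $a\equiv1\bmod\pP_5$ for $d_k=257$, that $a\equiv-1\bmod\pP_7$ for $d_k=1957$ and for $d_k=4352$ (with $\pP_7=(\theta-1)$), and that $a\equiv9\bmod\pP_{13}$ for $d_k=38569$. In the row with two factors $u$ we intersect the two subgroups. By (\ref{vol}), the resulting group has $\chi=1$.

It is torsion-free, because every prime $\ell$ satisfying (\ref{ell}) divides $u$. In most rows this follows from the first and the last condition in (\ref{ell}). In the other rows one uses the following facts.
\begin{itemize}
\item $\sqrt{-1}\in k_v$ for the dyadic $v\in R$ if $d_k=28,60,316,4352,4752$.
\item $\sqrt{-3}\in k_v$ for the prime $v\in R$ over $3$ if $d_k=24,33,60,321,2304$.
\item $\zeta_5\in k_{\pP_5}$ if $d_k=2000$.
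\end{itemize}
For the two cubic fields here, $k_v=\QQ_p(\sqrt{d_k})$. The field with $d_k=4352$ is generated by a square root of $5+2\sqrt2$, and $-(5+2\sqrt2)$ is a square in $\QQ_2(\sqrt2)$. The field with $d_k=4752$ contains $\sqrt3$, and $\sqrt{-3}\in k_{\pP_4}$.

In the seven remaining rows only $\ell=2,3$ can occur. We use that $\Nrd(\zeta_4-1)=2$ and $\Nrd(\zeta_3-1)=3$. So neither $\zeta_4$ nor $\zeta_3$ is congruent to $\pm1$ modulo $p\OO_v$ if $k_v=\QQ_p$.

\emph{$d_k=1957$ and $d_k=2777$, with $R=\emptyset$.} The principal congruence subgroups of $\Gamma^1_\emptyset$ of level $\pP_3$, resp.\ $\pP_2$, are torsion-free. Their index is $12$, resp.\ $6$, so $\chi=1$.

\emph{$d_k=229$, with $R=\{\pP_4\}$ or $\{\pP_7\}$.} The unit $\epsilon=\theta+2$ is totally positive, and $-\epsilon\equiv2\bmod\pP_7$ is a square. Take $\Delta_1$ in the first case and $\Delta_\epsilon$ in the second. This group has $\chi=1/2$, and its elements of prime order are involutions of norm $1$. Reduction modulo $\pP_2$ maps them to transpositions in $\PGL_2(\FF_2)=S_3$. So the kernel of the sign character is a lattice of a fake quadric.

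\emph{$d_k=229$ with $R=\{\pP_2\}$, and $d_k=17$ with $R=\{\pP_2,\pP_2'\}$.} For $v=\pP_2$ we have $k_v=\QQ_2$ and $B_v^*/k_v^*(1+2\OO_v)\cong S_4$. The group $\Gamma^1_\emptyset$ maps onto $A_4$, and its elements of order $2$ and $3$ have non-trivial image. The odd permutations come from the elements whose norm has odd valuation.

For $d_k=229$ we have $\epsilon\equiv-1\bmod8$ in $k_v$. So the kernel of $\Delta_\epsilon\to A_4$ is torsion-free, and it has $\chi=1$. For $d_k=17$, each of the generators $(5\pm\sqrt{17})/2$ of $H$ is $-1$ modulo $8$ at one of the two dyadic places. So $T=\{1,2\}$, and the kernel of $N\Gamma_\OO^+\to S_4$ is torsion-free of index $24$.

\emph{$d_k=13$, with $R=\{\pP_3,\pP_3'\}$.} Let $a=(5+\sqrt{13})/2$ and $v=(a)$. At the other prime over $3$ we have $a\equiv-1$. So the elements of prime order of $\Delta_a$ have norm $1$, and $\chi(\Delta_a)=1/6$.

Write $B_v=\QQ_3(i)\oplus\QQ_3(i)\Pi$ with $\Pi^2=3$. The group $B_v^*/k_v^*(1+3\OO_v)$ acts on $\FF_9$ by affine maps: $1+z\Pi$ is the translation by $z$, a unit $x$ of $\QQ_3(i)$ is the multiplication by $x/\bar x$, and $\Pi$ is the conjugation. Since $a\in-3k_v^{*2}$, the linear parts of the elements of $\Delta_a$ are $z\mapsto\pm z$ and $z\mapsto\pm\bar z$. So $\Delta_a$ acts on the three points of $\FF_9/\FF_3$.

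An involution of norm $1$ has linear part $-1$ and acts non-trivially. An element of order $3$ has the form $x+z\Pi$ with $x+\bar x=-1$ and $x\bar x-3z\bar z=1$. This gives $z\bar z\equiv-1\bmod3$, so it is a translation by an element outside $\FF_3$. Hence $\Delta_a\to S_3$ is surjective with torsion-free kernel.
\end{proof}

\subsection{Possible fields and quaternion algebras}
We use the following part of the enumeration of Kirschmer and Lorch \cite{KL}; see also \cite{Ki} and \cite[Section 26.7]{VoB}.
\begin{quote}
\emph{Exactly $30$ totally real number fields, $\QQ$ included, admit a totally definite quaternion order of type number one.}
\end{quote}

\begin{lemma}\label{thirty}
If $A$ has type number one, then $k$ is one of the $29$ fields of Table \ref{fields}.
\end{lemma}
\begin{proof}
It suffices to find an order of type number one over each of these $29$ fields. For all but $d_k=36497$ this is done by Theorems \ref{exist} and \ref{typeone}.

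For that field take $R=\{\pP_3\}$, so that $M=1/6$. By Lemma \ref{torsion}, the group $F=N\Gamma_\OO^+$ of some maximal order of $A$ has an element of order $3$. As $F$ embeds into $A_{\pP_3}^*/k_{\pP_3}^*$, its Sylow $3$-subgroup is normal. So $F$ is cyclic or dihedral. The field $k$ contains no irrational number $\cos2\pi/\nu$, and $3\notin H$. Hence $|F|\le6$, and this order exhausts the mass.
\end{proof}

\begin{lemma}\label{list}
If $A$ has type number one, then $(k,R)$ appears in Table \ref{quad} or Table \ref{high}, or it is one of the following five pairs, written as $(d_k;R)$:
\begin{equation}\label{five}
(21;\pP_3,\pP_7),\quad(257;\pP_7),\quad(38569;\pP_7),\quad(257;\pP_3),\quad(36497;\pP_3).
\end{equation}
The first three have $I=2$, and the last two have $I=6$.
\end{lemma}
\begin{proof}
We have $t=1$ and $I\prod_{v\in R}e_v=1/m$. If $g=1$, then $T$ contains a class $\delta$ with odd valuation at all places of $R$, so $I$ is even.

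These conditions leave few sets $R$ over each field of Table \ref{fields}. For example, over $\QQ(\sqrt5)$ the quotient $30/\prod e_v$ must be an integer. The primes of norm $4,5,9,11,31,41$ have $e_v=\frac32,2,4,5,15,20$, and one obtains the six sets of Table \ref{quad}.

Doing the same for the other fields, one finds the pairs named in the lemma and those of Table \ref{out}. For each of the latter, the last column gives elements of $T$ for a suitable conjugate of $R$, or a torsion prime $\ell$. In each case this contradicts Corollary \ref{finite}.
\end{proof}

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{|r|c|c|c||r|c|c|c|}
\hline
$d_k$&$R$&$I$&obstruction&$d_k$&$R$&$I$&obstruction\\
\hline
12&2, 49&1&14&28&2, 3, 3, 7&2&$3(3+\sqrt7),\ 6(3+\sqrt7)$\\
12&3, 25&1&10&33&2, 2&8&$\ell=3$\\
17&2, 13&2&$(5+\sqrt{17})/2,\ \delta$&33&2, 2, 3, 17&1&$2(6+\sqrt{33})$\\
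21&3, 5&3&$6+\sqrt{21}$&148&2, 5, 13&2&$2,\ \delta$\\
21&5, 7&1&$(7+\sqrt{21})/2$&229&13&1&$\theta+2$\\
21&3, 4, 5, 5&1&10&257&3, 5, 7&1&$\theta+3$\\
24&2, 5&4&$\ell=3$&316&2&6&$1,\ \delta$\\
24&5, 5&1&5&321&3&4&$\ell=3$\\
24&2, 3, 5, 5&2&$5(3+\sqrt6),\ 10(3+\sqrt6)$&1125&5, 31&1&$\pi_{31}$ or $3\pi_{31}$\\
28&3, 3&3&1&1125&9, 16&1&6\\
28&3, 7&1&1&36497&13&1&$(\theta^2-2)(\theta^2-\theta-1)$\\
\hline
\end{tabular}
\caption{Excluded pairs. For $d_k=17,316,321$, the set $R$ is the one not chosen before.}\label{out}
\end{table}

\section{The five remaining pairs}
\subsection{Congruence subgroups}
To exclude the pairs (\ref{five}) we need to know all subgroups of index $2$ and $6$ of certain lattices. The following lemma is a case of Serre's congruence subgroup conjecture for which we know no published proof (compare \cite{Ra}), so we give one. It is used only for these five pairs. The idea of studying coverings through the reduction of a Hecke correspondence goes back to Ihara's work on curves \cite{Ih}.

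We use the following theorem. \emph{If $\mathcal P$ is a set of primes of $k$ which has positive Dirichlet density and is disjoint from $R$, then every $\mathcal P$-arithmetic subgroup of $B^1$ is a $\mathcal P$-congruence subgroup.} This is \cite[Theorem 1.1]{Ra}, which extends \cite{PR} and \cite{RR}. The Margulis--Platonov conjecture assumed there is known for $B^1$.

\begin{lemma}\label{csp}
Let $R\neq\emptyset$. Then every subgroup of finite index in $\OO^1$ contains a principal congruence subgroup.
\end{lemma}
\begin{proof}
Fix an integer $d$. For a finitely generated discrete or profinite group $\Lambda$, let $Q(\Lambda)$ be the quotient by the intersection of all (open) subgroups of index at most $d$. This is a finite group whose order has no prime factor greater than $d$. It suffices to show that the kernel of $\Lambda\to Q(\Lambda)$ is a congruence subgroup, for one congruence subgroup $\Lambda\subset\OO^1$ and all $d$.

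\emph{Step 1: integral models.} Let $L$ be the compositum of $k$ with an imaginary quadratic field, chosen so that some prime of $R$ splits in $L$. Then $B\otimes_kL$ is a division algebra. Consider the unitary Shimura variety of PEL type attached to it in \cite[\S6]{De}, at a small neat level. Its derived group is $B^1$, and its identity component is $X_\Lambda$ for a torsion-free congruence subgroup $\Lambda\subset\OO^1$.

Let $\mathcal P$ consist of the primes of $k$ over the sufficiently large rational primes $p>d$ which split completely in $L$. It has positive density. Dropping the conditions at $\mathcal P$ in the definition of $\Lambda$ gives a $\mathcal P$-arithmetic group $\Lambda_{\mathcal P}$. This group acts on the restricted product of the trees of the groups $\SL_2(k_\pP)$, $\pP\in\mathcal P$. At such a prime $p$ the unitary similitude group is $\QQ_p^*\times\prod_{\pP\mid p}\GL_2(\QQ_p)$. Therefore the stabilizer $\Lambda_x$ of any vertex $x$ uniformizes a component of the same Shimura variety.

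Let $x,y$ be vertices which are adjacent in the direction of $\pP\mid p$, and let $W$ be the ring of Witt vectors of $\overline\FF_p$. By \cite[\S5]{Ko}, the moduli problem is represented by a smooth projective scheme $\mathcal M$ over $W$. Up to Morita equivalence and duality, the $p$-divisible group of the universal abelian scheme is a product of groups of height $2$, one for each prime of $k$ over $p$. Two of them have dimension $1$. Choose the embedding $W\subset\CC$ so that the factor $\mathcal G$ at $\pP$ is one of these.

Let $\mathcal M_0$ be the projective $\mathcal M$-scheme of finite flat subgroups $C\subset\mathcal G[p]$ of order $p$. Replacing $\mathcal G$ by $\mathcal G/C$ defines a second map $\mathcal M_0\to\mathcal M$. Passing to components, we obtain a model $\mathcal X_x\leftarrow\mathcal X_0\to\mathcal X_y$ of the correspondence
$$X_{\Lambda_x}\longleftarrow X_{\Lambda_x\cap\Lambda_y}\longrightarrow X_{\Lambda_y}.$$

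By the Serre--Tate theorem, $\mathcal M_0\to\mathcal M$ is formally the product of a line with the map from the modular curve of level $\Gamma_0(p)$ to the one of level prime to $p$. So by \cite[V.1]{DR}, $\mathcal X_0$ is flat over $W$, and its special fibre is the reduced union of two smooth surfaces $Z_1,Z_2$. They are defined by the condition that $C$, resp.\ $\mathcal G[p]/C$, is the kernel of Frobenius.

For either projection, every geometric point of the special fibre has exactly one preimage on each $Z_i$. So $Z_i$ maps to the special fibres of $\mathcal X_x$ and $\mathcal X_y$ by universal homeomorphisms. These induce isomorphisms of fundamental groups \cite[IX.4.10]{SGA}.

\emph{Step 2: the image of $\Lambda_x\cap\Lambda_y$ in $Q(\Lambda_x)\times Q(\Lambda_y)$ is the graph of an isomorphism.} Call this image $P$. As $p>d$, the Galois coverings with groups $Q(\Lambda_x)$ and $Q(\Lambda_y)$ extend to \'etale coverings of $\mathcal X_x$ and $\mathcal X_y$, and $Q(\pi_1)$ is unchanged by specialization \cite[X.3.9]{SGA}. By Step 1, both coverings pull back to the covering of $Z_i$ with group $Q(\pi_1(Z_i))$. So the image of $\pi_1(Z_i)$ in $Q(\Lambda_x)\times Q(\Lambda_y)$ is the graph of an isomorphism.

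Let $\mathcal Y$ be a component of the fibre product of the two coverings pulled back to $\mathcal X_0$. It is proper and flat over $W$ with reduced special fibre. Hence $\mathcal Y_\CC$ is connected, $\mathcal Y\to\mathcal X_0$ is Galois with group $P$, and $\pi_1(\mathcal Y_\CC)$ maps onto the fundamental group of the special fibre \cite[X.2.4]{SGA}.

Now $\mathcal Y_\CC$ is the quotient by an irreducible lattice, so $b_1(\mathcal Y_\CC)=0$. The dual graph of the special fibre is therefore a finite tree. The group $P$ acts on it and preserves the two classes of vertices lying over $Z_1$ and $Z_2$. So $P$ fixes a vertex. The stabilizer of a vertex is conjugate to the image of $\pi_1(Z_1)$ or $\pi_1(Z_2)$, and the claim follows.

\emph{Step 3: conclusion.} For finite $\Sigma\subset\mathcal P$, the corresponding $\Sigma$-arithmetic group $\Lambda_\Sigma$ acts on a finite product of trees, with a cube as strict fundamental domain. Hence it is the direct limit of the stabilizers of the faces of this cube \cite[II.12.21]{BH}.

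Let $x$ be a vertex of the cube. The kernel of $\Lambda_x\to Q(\Lambda_x)$ is dense in the stabilizer $\prod_{\pP\in\Sigma}\SL_2(\ZZ_p)$ of $x$, because the latter is generated by pro-$p$ groups with $p>d$. So the stabilizer of the cube maps onto every $Q(\Lambda_x)$. The isomorphisms of Step 2 commute with these surjections. They are therefore compatible with one another, and $\Lambda\to Q(\Lambda)$ extends to $\Lambda_\Sigma$.

These extensions are compatible as $\Sigma$ grows, and they define a homomorphism $\Lambda_{\mathcal P}\to Q(\Lambda)$. By the theorem quoted above, its kernel is a $\mathcal P$-congruence subgroup. Intersecting with $\Lambda$ proves the lemma.
\end{proof}

\subsection{Elements of order two}
Let $R\neq\emptyset$ and $\widehat B=B\otimes_k\Ad_f$. For $\Gamma\in\cc(k,B)$ let $\widetilde\Gamma$ be its preimage in $B^*$, let $U$ be the closure of $\widetilde\Gamma\cap B^1$ in $\widehat B^1$, and put $\overline\Gamma=\widetilde\Gamma U$. By Lemma \ref{csp} and strong approximation, $U$ is open and $\overline\Gamma\cap B^*=\widetilde\Gamma$. Moreover $\overline\Delta/\overline\Gamma=\Delta/\Gamma$ for every lattice $\Delta\supset\Gamma$.

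\begin{lemma}\label{trace}
If $\overline\Gamma$ contains an element $x$ of reduced trace zero, then $\Gamma$ contains an involution.
\end{lemma}
\begin{proof}
We have $x^2=-a$ with $a\in k$ totally positive. Then $L=k(\sqrt{-a})$ embeds into $B$, and $x=hyh^{-1}$ with $y\in B$ and $h\in\widehat B^*$. Since $B$ is unramified at a real place which becomes complex in $L$, every finite idele of $k$ is the product of an element of $\Nrd(B^*)$ and a norm from $L$. After conjugating $y$ in $B^*$, we may therefore assume $\Nrd(h)=1$. By strong approximation $h=u\beta$ with $u\in U$ and $\beta\in B^1$. Then $\beta y\beta^{-1}=u^{-1}xu$ lies in $\widetilde\Gamma$.
\end{proof}

\begin{lemma}\label{nofive}
For the five pairs (\ref{five}), the class $\cc(k,B)$ contains no lattice of a fake quadric.
\end{lemma}
\begin{proof}
Let $\Gamma\subset\Delta=\Gamma^+_{S,\OO}$ be such a lattice, with $S$ as small as possible. Then for each $v\in S$ some element of $\Gamma$ has a norm of odd valuation at $v$. By Theorem \ref{typeone} we have $t=1$, so $[\Delta:\Gamma]\prod_{v\in S}\frac{Nv+1}2=I$. None of the four fields has a prime of norm $2$. So for $w\notin R$ the group $\OO_w^1$ has no subgroup of index $2$. It is perfect if $Nw\geq4$.

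Suppose that $S\neq\emptyset$. The index formula allows only $d_k=257$, with $(R,S)$ equal to $(\{\pP_7\},\{\pP_3\})$ or $(\{\pP_3\},\{\pP_5\})$, and then $[\Delta:\Gamma]\le2$. The group $H(R\cup S)$ is generated by the unit $\theta+2$ and by $\theta+3$, resp.\ $\theta(\theta+1)$. So $\widetilde\Gamma$ contains an element $\gamma$ whose norm $a$ has odd valuation at both places $v\in R\cup S$.

At such a place $v\mid p$, the element $-\gamma^2/a=-\gamma/\bar\gamma$ topologically generates a pro-$p$ group. This group lies in $U$, as $p$ is odd, and it contains a square root $z$ of $-\gamma^2/a$. Then $\gamma z^{-1}$ has trace zero at $v$. At all other places $w$ the group $U$ contains $\OO_w^1$, and $\gamma\OO_w^1$ contains an element of trace zero. This contradicts Lemma \ref{trace}.

So $S=\emptyset$ and $[\Delta:\Gamma]=I$. We claim that $\OO^1_w\subset U$ for all $w\notin R$. This is clear if $I=2$. If $I=6$, then $\OO_w^1$ is a perfect normal subgroup of $\overline\Delta$. If it acts non-trivially on the six cosets, it acts through a transitive group $A_5$ or $A_6$. The centralizer of this group is trivial, so all other local factors act trivially. Since $1\in T$, the group $\Gamma^1_\emptyset$ contains an involution. It acts as an even permutation of six points, so it fixes a coset, and $\Gamma$ has torsion. This proves the claim.

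Let $R=\{v\}$. Then $H=\{1,\epsilon\}$, where $\epsilon=\theta+2$ for $d_k=257$ and $38569$, and $\epsilon=(\theta^2-2)(\theta^2-\theta-1)$ for $d_k=36497$. In all four cases $\epsilon$ is a non-square unit at $v$. So the projection of $\overline\Delta$ to $B_v^*/k_v^*$ has image $\OO_v^*k_v^*/k_v^*$, and its kernel $k^*\prod_{w\neq v}\OO_w^1$ lies in $\overline\Gamma$. The Sylow $2$-subgroups of the image are cyclic of order $Nv+1\in\{4,8\}$. As $4\nmid I$, the image of $\overline\Gamma$ contains an involution. This involution is a square, so it comes from an element of $\OO_v^1$ of trace zero. Again Lemma \ref{trace} gives a contradiction.

Finally let $d_k=21$. Then $\overline\Gamma$ is the kernel of a character $\psi:\overline\Delta\to\{\pm1\}$. For $q=3,7$ the group $\OO^1_{\pP_q}$ has a unique non-trivial quadratic character $\psi_q$, which factors through the cyclic quotient of order $q+1$. On elements of trace zero, $\psi_3=-1$ and $\psi_7=1$. Since $\Gamma$ is torsion-free and $1\in T$, the restriction of $\psi$ to $\OO^1$ is $\psi_3$ or $\psi_3\psi_7$.

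Take $\gamma\in\widetilde\Delta$ of norm $a=(7+\sqrt{21})/2$, and put $x=\gamma^2/a=\gamma/\bar\gamma\in\OO^1$. As $a$ is a non-square modulo $\pP_3$, the reduction of $x$ at $\pP_3$ has order $4$, so $\psi_3(x)=-1$. As $a$ generates $\pP_7$, the reduction of $x$ at $\pP_7$ is $-1$, so $\psi_7(x)=1$. Hence $\psi(\gamma)^2=\psi(x)=-1$, which is absurd.
\end{proof}

\subsection{Classification results}
\begin{thm}\label{main}
The class $\cc(k,B)$ contains a lattice of a fake quadric if and only if $(k,R)$ is isomorphic to one of the $59$ pairs of Tables \ref{quad} and \ref{high}.

Up to conjugation in $\aut(\HH\times\HH)$, exactly $138$ commensurability classes of irreducible lattices in $\psl_2(\RR)\times\psl_2(\RR)$ contain a lattice of a fake quadric. They are distributed as follows.
\begin{center}
\begin{tabular}{|l|cccc|c|}
\hline
$[k:\QQ]$&$2$&$3$&$4$&$5$&$\geq6$\\
\hline
fields $k$&$10$&$8$&$8$&$2$&$0$\\
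pairs $(k,R)$&$28$&$19$&$10$&$2$&$0$\\
commensurability classes&$28$&$49$&$41$&$20$&$0$\\
\hline
\end{tabular}
\end{center}
\end{thm}
\begin{proof}
The first statement follows from Theorems \ref{typeone} and \ref{exist} and Lemmas \ref{list} and \ref{nofive}. The commensurability classes over $k$ correspond to the $\aut(k)$-orbits of the data consisting of $R$ and an unordered pair of real places. For $n=2$ each row of Table \ref{quad} gives one class.

Among the other fields, $\aut(k)$ has order $3$ for $d_k=49,81,169$ and order $2$ for $d_k=725,4352,4752$. It is cyclic of order $4$ for $d_k=1125,2000$, a four group for $d_k=2304$, and trivial otherwise. In the order of Table \ref{high}, the cubic fields contribute $11,7,9,4,9,3,3,3$ classes, the quartic fields $4,4,12,2,3,6,6,4$, and the quintic fields $10$ each.
\end{proof}

The same results give the criterion announced in the introduction.

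\begin{cor}
Let $(k,R)$ be different from $(\QQ(\cos2\pi/15),\emptyset)$ and from the pairs (\ref{five}). Then $\cc(k,B)$ contains a lattice of a fake quadric if and only if $A$ has type number one.
\end{cor}

\begin{remark}
In the notation of \cite{Dz}, the proof of Theorem \ref{exist} gives lattices in the classes $[\QQ(\sqrt{13}),v_3v_3',\emptyset,12]$ and $[\QQ(\sqrt{17}),v_2v_2',\emptyset,24]$, which were left open there. The six pairs of Table \ref{quad} which do not occur in \cite{Dz} are
$$(5;\pP_4,\pP_9),\quad(5;\pP_5,\pP_{11}),\quad(21;\pP_3,\pP_4),\quad(28;\pP_2,\pP_3),\quad(28;\pP_2,\pP_7),\quad(33;\pP_2,\pP_3).$$
Here we read the entry $v_2v_{31}$ over $\QQ(\sqrt5)$ in that paper as $v_5v_{31}$, in accordance with its proof. Note also that for $(38569;\pP_{13})$ the maximal lattice $N\Gamma_\OO^+$ is itself a lattice of a fake quadric.
\end{remark}

\begin{remark}
One commensurability class may contain many lattices of fake quadrics, and we do not count the surfaces up to isomorphism. Nor do we treat lattices which interchange the two factors. For these, the factor preserving subgroup has $\chi=2$, and Theorem \ref{JL} does not apply.
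\end{remark}

\end{document}
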